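# $L^2$-torsion under measure equivalence and inner amenability

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lück, Sauer and Wegner conjectured that measure equivalent groups have proportional $L^2$-torsion. They proved this for uniform measure equivalence, under a determinant hypothesis. We prove it for arbitrary measure equivalence, under the same hypothesis. As an unconditional consequence, volume is an orbit equivalence invariant of hyperbolic 3-manifold groups. We also prove, for sofic groups, Lück's conjecture that an infinite amenable normal subgroup forces $L^2$-torsion to vanish. Finally, we show that inner amenable groups have vanishing mod-$p$ and torsion homology growth in all degrees, answering a question of Uschold.

## 1. Introduction

Let $G$ be of type F, that is, with a finite classifying space. If all its $\ell^2$-Betti numbers vanish, its $L^2$-torsion is
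$$\rho^{(2)}(G)=-\sum_j(-1)^j\log\det d_j .$$
Here $d_j$ are the cellular differentials of the universal cover, and $\det$ is the Fuglede–Kadison determinant on the orthogonal complement of the kernel. One normally assumes a determinant hypothesis to ensure that this number is finite and independent of the model.

Following [LSW], an essentially free probability measure preserving (p.m.p.) action *satisfies MDC* if every matrix over the integral groupoid ring of its orbit relation has determinant at least $1$. A group satisfies MDC if all such actions do. We use two known facts.

- **(M1)** Free groups satisfy MDC, and so does the Bernoulli shift of every infinite sofic group [EL].
- **(M2)** If $N\lhd G$ satisfies MDC and $G/N$ is amenable, then $G$ satisfies MDC [LSW, Theorem 3.1].

Actions on $(X,\mu_X)$ and $(Y,\mu_Y)$ are *stably orbit equivalent with index $c$* if there are subsets $X_0,Y_0$ meeting almost every orbit, with $c=\mu_X(X_0)/\mu_Y(Y_0)$, and an isomorphism of the restricted orbit relations that preserves the normalized measures. Two groups are measure equivalent with index $c$ exactly when they have essentially free p.m.p. actions of this kind ([Fu]; see [LSW, Theorem 2.3]).

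### Measure equivalence

Gaboriau [Ga] proved that measure equivalent groups have proportional $\ell^2$-Betti numbers. The analogous problem for $L^2$-torsion is [L1, Question 7.35] and [LSW, Conjecture 1.2]. To my knowledge, the best general result is [LSW, Theorem 1.10]. It gives proportionality when $G$ satisfies MDC and the measure equivalence is *uniform*, meaning that its cocycles are bounded. We remove all assumptions on the cocycles.

**Theorem A.** *Let $G$ and $H$ be of type F, and suppose that all $\ell^2$-Betti numbers of $G$ vanish. Suppose that essentially free p.m.p. actions of $G$ and $H$ are stably orbit equivalent with index $c$, and that the action of $G$ satisfies MDC. Then both $L^2$-torsions are defined, are independent of the finite models, and satisfy*
$$\rho^{(2)}(G)=c\,\rho^{(2)}(H).$$
*In particular, if $G$ satisfies MDC, this holds for every measure equivalence of index $c$.*

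The conjecture as printed in [LSW] also asserts the determinant conjecture for $G$ and $H$. We do not prove that assertion, and we keep MDC as a hypothesis. A counterexample to the unrestricted determinant conjecture has been announced [OAI]. The following consequences are unconditional.

**Corollary B.**

1. *Let $G$ be an $\ell^2$-acyclic group of type F that is virtually free-by-cyclic, or the fundamental group of a finite-volume hyperbolic 3-manifold. If $G$ is measure equivalent with index $c$ to a group $H$ of type F, then $\rho^{(2)}(G)=c\,\rho^{(2)}(H)$.*
2. *Let $M,M'$ be orientable finite-volume hyperbolic 3-manifolds. Every measure equivalence from $\pi_1M$ to $\pi_1M'$ has index $\operatorname{vol}M/\operatorname{vol}M'$. Hence orbit equivalence forces equal volume, and the orbit relation of every free ergodic p.m.p. action of $\pi_1M$ has trivial fundamental group.*

The rigidity theorems of Bader, Furman and Sauer for hyperbolic lattices [BFS] require integrable couplings.

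### Amenable and inner amenable normal subgroups

A countable group is *inner amenable* if it carries an atomless conjugation-invariant mean. Infinite amenable groups are examples. Tucker-Drob [TD1] recently proved that all $\ell^2$-Betti numbers of inner amenable groups vanish.

Lück conjectured that a closed aspherical manifold has zero $L^2$-torsion if its fundamental group has an infinite amenable normal subgroup [L1, Conjecture 11.3]. Wegner [We] proved this for *elementary* amenable normal subgroups, assuming the determinant conjecture for the group. Li and Thom [LT] proved it when the whole group is amenable.

**Theorem C.** *Let $G$ be of type F, with an inner amenable normal subgroup. Suppose that $G$ is sofic or, more generally, that some essentially free p.m.p. action of $G$ satisfies MDC. Then $G$ is $\ell^2$-acyclic and $\rho^{(2)}(G)=0$.*

A sequence of finite-index subgroups $G_i\le G$ is *Farber* if, for each $g\neq1$, the proportion of points of $G_i\backslash G$ fixed by $g$ tends to zero.

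**Theorem D.** *Let $G$ be of type $FP_{n+1}$, with an inner amenable normal subgroup. For every Farber sequence $(G_i)$ and every field $\mathbb F$,*
$$\frac{\dim_{\mathbb F}H_n(G_i;\mathbb F)}{[G:G_i]}\to0,\qquad \frac{\log|\operatorname{tors}H_n(G_i;\mathbb Z)|}{[G:G_i]}\to0 .$$

This answers [U, Question 1.5]. Uschold proved the case $n=1$ for finitely presented, virtually torsion-free inner amenable groups, and all degrees for inner amenable right-angled Artin groups. For amenable groups and certain normal subgroups, see [KKN, L2, ABFG, LLMSU]. Theorems C and D require no finiteness property of the normal subgroup.

### Method

One step resembles the key idea of [TD1]. An algebraic chain homotopy that is not available on a whole $\ell^2$-complex can still be used on a *window*. The loss is measured by the boundary of the window, however large the homotopy is. In [TD1] the loss is a dimension. We prove an analogous statement for determinants.

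Section 3 writes $L^2$-torsion as a difference of two nonnegative quantities, which measure the denominators needed to split the complex. Section 4 uses windows to show that both are monotone under unbounded homotopy retractions. This gives Theorem A. Sections 6 and 7 construct retractions through small complexes, which give Theorems C and D.

Several ideas are borrowed. The entropy interpretation of determinants [LT, Ha] suggested Theorem 4.1. Writing rational expressions as Schur complements is the classical linearization trick. Bounding homology by small retracts is the principle of [LLMSU]. Lemma 2.1 is an invariant analogue of Lyons's basis theorem [Ly]. Proposition 6.1 is modelled on F-structures [CG] and uses nonamenable centralizers as in [TD2].

## 2. Linear algebra over an equivalence relation

Let $\mathcal R$ be a countable Borel equivalence relation on a standard Borel space $\Omega$, preserving a finite measure $\mu$. Null sets are ignored. Its von Neumann algebra has the trace $\tau(T)=\int T(\omega,\omega)\,d\mu$, which we extend to matrices without normalization. Let $\mathcal U$ be the algebra of affiliated operators.

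A *cell set* is a Borel set $\Sigma\subset\Omega\times\{1,\dots,m\}$. It determines a *based module* $1_\Sigma\,\mathcal U^m$. Borel subsets of $\Sigma$ determine its *coordinate projections*. An *operator* is a $\mathcal U$-linear map. A *submodule* is the range of an orthogonal projection, and its dimension is the trace of that projection.

We use three standard facts.

- **(F1)** Kernels and images of operators are submodules. Dimension is additive and vanishes only on $0$. A finite complex of bounded operators is $L^2$-acyclic if and only if it is exact over $\mathcal U$ [L1, Chapter 8].
- **(F2)** The quantity $\|T\|_{\log}=\tau(\log(1+|T|))$ is subadditive and does not increase under multiplication by contractions. Call $T$ *log-integrable* if it is finite. Such operators are closed under sums and products. If $T$ is log-integrable and $e_k$ are projections with $\tau(e_k)\to0$, then $\|e_kT\|_{\log}\to0$ [FK; HS, §2].
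- **(F3)** For an isomorphism $T$ between submodules, put $\ell(T)=\tau(\log|T|)$, computed on the domain. On isomorphisms with $T$ and $T^{-1}$ log-integrable, $\ell$ is additive under composition. On a block triangular one with invertible diagonal blocks, it is the sum of the values on those blocks [HS, §2].

### Integer matrices and windows

An *integer matrix* between cell sets is a Borel integer-valued function on pairs of cells lying over equivalent points, with finitely many nonzero entries in each column. Thus, over each $\mathcal R$-class, it is a homomorphism of free abelian groups. It is *tame* if the $\ell^1$-norms of its rows and columns are uniformly bounded. The tame matrices are the matrices over the groupoid ring $\mathbb Z\mathcal R$. They are bounded operators.

A *window* for an integer matrix $T$ is a coordinate projection $p$ such that $Tp$ is tame. There are always windows $p_k\uparrow1$. Indeed, by the Feldman–Moore theorem, $\mathcal R$ is the union of the graphs of automorphisms $\phi_1,\phi_2,\dots$. Let $p_k$ select a cell over $\omega$ if its column has $\ell^1$-norm at most $k$ and is supported over $\{\phi_1\omega,\dots,\phi_k\omega\}$.

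The operators $Tp_k$ converge in measure to an operator over $\mathcal U$, also denoted $T$. This assignment respects sums. It respects products $T'T$ because the cells of $p_k$ whose columns lie in the $k$-th window of $T'$ also exhaust the cell set.

### Pivots

**Lemma 2.1.** *Let $F$ be a based module.*

1. *For every submodule $P\subset F$, some coordinate projection $a$ maps $P$ isomorphically onto $aF$.*
2. *For every operator $N$ with domain $F$, there is a coordinate projection $b$ such that $N$ maps $bF$ isomorphically onto $NF$.*

*Proof.* We first prove the following.

$(*)$ *If $Q\ne0$ is a submodule of a based module, there is a coordinate projection $e\ne0$ with $\dim eQ\ge\frac23\tau(e)$.*

Let $\pi$ be the projection onto $Q$, and let $\pi_0$ be its diagonal part. Choose $\lambda>0$ and a coordinate projection $e_0\ne0$ with $\pi_0\ge\lambda e_0$. Take finite partitions $e_0=\sum_i e_i$ that refine one another and separate points. The kernel of $\pi-\pi_0$ is square-integrable and vanishes on the diagonal. By dominated convergence, $\sum_i\|e_i(\pi-\pi_0)e_i\|_2^2\to0$. Hence some nonzero part $e$ satisfies
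$$\|e(\pi-\pi_0)e\|_2^2\le\lambda^2\tau(e)/3 .$$
Let $k$ be the projection onto $\operatorname{im}e\cap\ker\pi$. Then $e(\pi-\pi_0)ek=-\pi_0k$, so $\lambda^2\tau(k)\le\lambda^2\tau(e)/3$. Therefore $\dim eQ=\dim\operatorname{im}(\pi e)\ge\frac23\tau(e)$, which proves $(*)$.

For a coordinate projection $a$, put
$$\Delta(a)=\dim(P\cap(1-a)F)+\dim(P^\perp\cap aF)=\dim P+\tau(a)-2\dim aP .$$
This function is Lipschitz for the complete metric $\tau(|a-a'|)$. By Ekeland's variational principle, some $a$ satisfies
$$\Delta(a')\ge\Delta(a)-\tfrac14\tau(|a-a'|)\quad\text{for all }a'.$$
Suppose that $Q=P\cap(1-a)F\neq0$. Take $e\le1-a$ as in $(*)$. Since $\dim(a+e)P=\dim aP+\dim eQ$, we get $\Delta(a+e)\le\Delta(a)-\tau(e)/3$, a contradiction. The symmetry $(P,a)\leftrightarrow(P^\perp,1-a)$ shows that $P^\perp\cap aF=0$ as well. This proves (1).

For (2), apply (1) to $(\ker N)^\perp$. The resulting $b$ satisfies $bF\cap\ker N=0$ and $\tau(b)=\dim NF$. ∎

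## 3. Denominators and torsion

In Sections 3 and 4 we assume:

**(Det)** Every tame matrix $B$ that is invertible over $\mathcal U$ satisfies $\ell(B)\ge0$.

This follows from MDC. It implies that $B^{-1}$ is log-integrable.

Call an operator between based modules *rational* if it has a presentation
$$T=\alpha+\beta B^{-1}\gamma$$
with $\alpha,\beta,\gamma,B$ tame and $B$ invertible over $\mathcal U$. Rational operators are log-integrable. Define the *logarithmic denominator* $\delta(T)\ge0$ as the infimum of $\ell(B)$ over all presentations. For tame $\alpha,\beta,\gamma$, the definition gives
$$\delta(\alpha+\beta T\gamma)\le\delta(T),\qquad \delta(T_1\oplus T_2)\le\delta(T_1)+\delta(T_2).\tag{1}$$

**Lemma 3.1.** *Suppose that the rational operator $T=\alpha+\beta B^{-1}\gamma$ is invertible. Then*
$$B'=\begin{pmatrix}B&-\gamma\\ \beta&\alpha\end{pmatrix}$$
*is invertible and $\ell(B')=\ell(B)+\ell(T)$. Moreover, $T^{-1}$ is rational and*
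$$\ell(T)=\delta(T^{-1})-\delta(T).$$

*Proof.* We have
$$B'=\begin{pmatrix}1&0\\ \beta B^{-1}&1\end{pmatrix}\begin{pmatrix}B&-\gamma\\0&T\end{pmatrix}.$$
So $B'$ is invertible, and $T^{-1}$ is the lower right corner of $B'^{-1}$. Thus $T^{-1}$ is rational, and (F3) gives the formula for $\ell(B')$. Taking the infimum over presentations gives $\delta(T^{-1})\le\delta(T)+\ell(T)$. Exchanging $T$ and $T^{-1}$ gives the reverse inequality. ∎

A *complex* is a chain complex $C=C_0\oplus\dots\oplus C_n$ of based modules with tame differential $d$. Write $C_{\rm ev}$, $C_{\rm odd}$, $C_{\ge j}$ and $C_{>j}$ for the evident partial sums. Put $Z_j=\ker d_j$.

An *even splitting* is an operator $t:C_{\rm ev}\to C_{\rm odd}$ such that, for every even $j$:

- $t(C_j)\subset C_{>j}$;
- the component $t_j:C_j\to C_{j+1}$ satisfies $d_{j+1}t_jd_{j+1}=d_{j+1}$.

Components of degree $3,5,\dots$ are allowed. Odd splittings are defined by exchanging the parities. Put
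$$s_{\rm ev}(C)=\inf\{\delta(t):t\text{ is a rational even splitting}\},$$
and define $s_{\rm odd}(C)$ likewise. These definitions do not require $C$ to be exact.

**Lemma 3.2.** *Rational splittings exist, and both $s_{\rm ev}(C)$ and $s_{\rm odd}(C)$ lie in $[0,\sum_j\|d_j\|_{\log}]$.*

*Proof.* By Lemma 2.1, choose $b$ and $a$ so that the maps
$$bC_j\xrightarrow{\ d_j\ }\operatorname{im}d_j\xrightarrow{\ a\ }aC_{j-1}$$
are isomorphisms. Then $t_{j-1}=b(ad_jb)^{-1}a$ satisfies $d_jt_{j-1}d_j=d_j$. Also $\delta(t_{j-1})\le\ell(ad_jb)\le\|d_j\|_{\log}$. Take direct sums and use (1). ∎

Put $W_j=Z_j^\perp\subset C_j$. If $C$ is exact over $\mathcal U$, then $d_j$ restricts to an isomorphism $\bar d_j:W_j\to Z_{j-1}$. Its inverse is a compression of the operator $t_{j-1}$ just constructed, so it is log-integrable. Hence
$$\rho(C)=-\sum_j(-1)^j\ell(\bar d_j)$$
is a sum of finite terms.

**Proposition 3.3.** *If $C$ is exact over $\mathcal U$, then $\rho(C)=s_{\rm ev}(C)-s_{\rm odd}(C)$.*

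*Proof.* Use the ordered decompositions
$$C_{\rm ev}=Z_0\oplus W_2\oplus Z_2\oplus W_4\oplus\cdots,\qquad C_{\rm odd}=W_1\oplus Z_1\oplus W_3\oplus Z_3\oplus\cdots .$$
An operator $t$ is an even splitting exactly when $d+t:C_{\rm ev}\to C_{\rm odd}$ is lower triangular with diagonal
$$\bar d_1^{-1},\ \bar d_2,\ \bar d_3^{-1},\ \bar d_4,\ \dots .$$
Likewise, $t'$ is an odd splitting exactly when $d+t':C_{\rm odd}\to C_{\rm ev}$ is lower triangular with diagonal $\bar d_1,\bar d_2^{-1},\bar d_3,\dots$.

So $d+t'=(d+t)^{-1}$ defines a bijection between even and odd splittings. It preserves rationality by Lemma 3.1. Adding a tame matrix does not change $\delta$. Therefore corresponding rational splittings satisfy
$$\delta(t')-\delta(t)=\ell(d+t)=\sum_j(-1)^j\ell(\bar d_j)=-\rho(C).$$
Take infima. ∎

## 4. The window theorem

**Theorem 4.1.** *Let $C$ and $D$ be complexes. Let $f:C\to D$ and $g:D\to C$ be chain maps, and let $h$ be a chain homotopy with $1-gf=dh+hd$. Suppose that $f,g,h$ are integer matrices, not necessarily tame. Then*
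$$s_{\rm ev}(C)\le s_{\rm ev}(D),\qquad s_{\rm odd}(C)\le s_{\rm odd}(D).$$

*Proof.* We treat even splittings. The odd case is the same with the parities exchanged.

**Step 1: transport a splitting.** Let $t_D$ be a rational even splitting of $D$, with a presentation using the invertible matrix $B$. Put $t=gt_Df+h$ on $C_{\rm ev}$. This operator raises degrees, and for even $j$,
$$dt_jd=gfd+dhd=d\quad\text{on }C_{j+1}.$$
So $t$ is an even splitting of $C$. It has the form
$$t=\alpha+\beta B^{-1}\gamma,$$
where $\alpha,\beta,\gamma$ are integer matrices that need not be tame. Given $\varepsilon>0$, it suffices to construct a rational even splitting $t'$ with $\delta(t')\le\ell(B)+2\varepsilon$.

We first restate the definition of a splitting. Define tame maps $V:C\to C_{\rm ev}$ and $U:C\to C_{\rm odd}$ by
$$Vy=y_{\rm ev}+dy_{\rm odd},\qquad Uy=y_{\rm odd}.$$
An operator $t:C_{\rm ev}\to C_{\rm odd}$ is an even splitting if and only if
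$$(tV-U)(C_j)\subset Z_j\oplus C_{>j}\quad\text{for all }j.\tag{2}$$
For even $j$, this says that $t$ raises degrees. For odd $j$, it then says that $t_{j-1}dy-y$ is a cycle for each $y\in C_j$. Note that the right side of (2) decreases as $j$ increases.

**Step 2: choose two windows.** Choose a common window $p$ for $\alpha$ and $\gamma$ with
$$\|(1-p)V\|_{\log}<\varepsilon .$$
Put $\gamma_0=\gamma p$. The operator $B^{-1}\gamma_0V$ is now fixed and log-integrable. By (F2), we can choose a window $q$ for $\beta$ with
$$\|(1-q)B^{-1}\gamma_0V\|_{\log}<\varepsilon .$$
Define rational operators
$$T=\alpha p+\beta qB^{-1}\gamma_0,\qquad R=\alpha_0+\beta_0B^{-1}\gamma_0,$$
where
$$\alpha_0=\begin{pmatrix}1-p\\0\end{pmatrix},\qquad\beta_0=\begin{pmatrix}0\\1-q\end{pmatrix}.$$
Then $t=T$ on $\ker R$, and $N=RV$ satisfies $\|N\|_{\log}<2\varepsilon$.

**Step 3: repair the truncation.** Apply Lemma 2.1(2) to the composite of $N|_{C_j}$ with the projection onto $(NC_{>j})^\perp$. This gives a coordinate projection $b_j$ of $C_j$. Put $b=\bigoplus_j b_j$. By downward induction on $j$,
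$$N:bC_{\ge j}\to NC_{\ge j}\quad\text{is an isomorphism for every }j.\tag{3}$$
By Lemma 2.1(1), choose a coordinate projection $a$ that maps $NC$ isomorphically onto $\operatorname{im}a$. Then $K=aNb:bC\to\operatorname{im}a$ is invertible, and
$$\ell(K)\le\|N\|_{\log}<2\varepsilon .$$

Set $J=bK^{-1}aR:C_{\rm ev}\to C$. Since $V$ is onto, $\operatorname{im}R=NC$, and $a$ is injective on this module. So $aNJ=aR$ implies
$$R(1-VJ)=0.\tag{4}$$
If $y\in C_j$, then (3) gives $y'\in bC_{\ge j}$ with $Ny=Ny'$, and $JVy=y'$. Hence
$$JV(C_j)\subset C_{\ge j}.\tag{5}$$

Define
$$t'=T(1-VJ)+UJ .$$
By (4), we may replace $T$ by $t$ in this formula. It follows that
$$t'V-U=(tV-U)(1-JV).$$
By (2) and (5), $t'$ is an even splitting.

**Step 4: bound its denominator.** We have the presentation
$$K=a\alpha_0Vb+(a\beta_0)B^{-1}(\gamma_0Vb).$$
By Lemma 3.1, the tame matrix
$$B'=\begin{pmatrix}B&-\gamma_0Vb\\ a\beta_0&a\alpha_0Vb\end{pmatrix}$$
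is invertible, and $\ell(B')=\ell(B)+\ell(K)<\ell(B)+2\varepsilon$.

For $x\in C_{\rm ev}$, put $y=Jx\in bC$ and $w=B^{-1}\gamma_0(Vy-x)$. By (4) and the definition of $t'$,
$$B'\begin{pmatrix}w\\y\end{pmatrix}=\begin{pmatrix}-\gamma_0\\a\alpha_0\end{pmatrix}x,\qquad t'x=\alpha p\,x-\beta q\,w+(U-\alpha pV)y .$$
All coefficients here are tame. This is a presentation of $t'$ using $B'$, so $\delta(t')\le\ell(B)+2\varepsilon$. ∎

## 5. Measure equivalence

Over each $\mathcal R$-class, a complex determines a complex of free abelian groups. Call it *augmented* if, on every class, the homomorphism to $\mathbb Z$ sending each $0$-cell to $1$ kills boundaries. Call it a *resolution* if, on every class, this makes it a resolution of $\mathbb Z$.

**Lemma 5.1.** *If $D$ is augmented and $C$ is a resolution, there is an augmentation-preserving chain map $D\to C$ given by integer matrices. Any two such maps are homotopic through integer matrices.*

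*Proof.* Run the usual induction on degree. For each cell, one must choose a finite integral chain with a prescribed boundary or augmentation. One exists by exactness on the class. The Feldman–Moore theorem gives a Borel enumeration of the finite chains over the class of a given cell. Choose the first that works. ∎

Let $G$ act freely on the right on a finite measure space $X$, preserving the measure. Let $\widetilde K$ be the universal cover of a finite model of $BG$. The *induced complex* has cell sets $X\times_G\{j\text{-cells of }\widetilde K\}$. Over an orbit $O$, it is
$$\mathbb Z[O]\otimes_{\mathbb ZG}C_*(\widetilde K)\cong C_*(\widetilde K),$$
so it is a resolution. The moments of $d_j^*d_j$, and hence its spectral measure, are $\mu(X)$ times those computed over the group von Neumann algebra. Thus the induced complex is exact over $\mathcal U$ precisely when $G$ is $\ell^2$-acyclic. In that case its torsion is $\mu(X)\rho^{(2)}(\widetilde K)$.

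*Proof of Theorem A.* Give $\Omega=X\sqcup Y$ the measure $\mu_X/\mu_X(X_0)$ on $X$ and $\mu_Y/\mu_Y(Y_0)$ on $Y$. Let $\mathcal R$ be generated by the two orbit relations and the given isomorphism $X_0\to Y_0$. It preserves this measure. Each class is the union of one $G$-orbit and one $H$-orbit.

We check (Det). Partition $\Omega$ into countably many Borel sets, each of which embeds in $X$ by a partial isomorphism of $\mathcal R$. Let $B$ be tame and invertible, and let $e_k$ select the cells of its domain lying over the first $k$ sets. The matrix $e_kB^*Be_k$ is injective on $\operatorname{im}e_k$. After relabelling its cells, it is a matrix over the groupoid ring of $\mathcal R|_X$. By MDC,
$$A_k=e_kB^*Be_k+1-e_k$$
satisfies $\tau(\log A_k)\ge0$. The $A_k$ are uniformly bounded and converge strongly to $B^*B$. So for every $\varepsilon>0$,
$$\tau(\log(B^*B+\varepsilon))=\lim_k\tau(\log(A_k+\varepsilon))\ge0 .$$
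Letting $\varepsilon\downarrow0$ gives $\ell(B)\ge0$.

Choose any finite models of $BG$ and $BH$. Their induced complexes $C$ and $D$, with cells over $X$ and $Y$ respectively, are resolutions over $\mathcal R$. By Lemma 5.1, they are homotopy equivalent through integer matrices. Since $C$ is exact over $\mathcal U$, so is $D$.

Theorem 4.1, applied in both directions, gives $s_{\rm ev}(C)=s_{\rm ev}(D)$ and $s_{\rm odd}(C)=s_{\rm odd}(D)$. By Proposition 3.3,
$$\frac{\rho^{(2)}(G)}{\mu_X(X_0)}=\rho(C)=\rho(D)=\frac{\rho^{(2)}(H)}{\mu_Y(Y_0)} .$$
The two models were chosen independently, so neither side depends on its model. ∎

*Proof of Corollary B.* Virtually free-by-cyclic groups satisfy MDC by (M1) and (M2). So do surface groups, since their commutator subgroups are free. Finite-volume hyperbolic 3-manifolds virtually fibre over the circle [Ag, Wi], so their groups satisfy MDC by (M2). These groups are $\ell^2$-acyclic, and
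$$\rho^{(2)}(\pi_1M)=-\operatorname{vol}(M)/6\pi\neq0$$
by [LS]. Both parts now follow from Theorem A. For the last assertion, an element of the fundamental group of an orbit relation is the index of a stable orbit equivalence of the action with itself. ∎

## 6. Amenable subgroups along simplices

From now on, $G$ is countable and $N\lhd G$ is inner amenable.

Call a simplicial $G$-complex $K$ *regular* if $G$ acts freely on its vertices, there are finitely many orbits of simplices, and no simplex has two vertices in the same orbit. Then $G$ acts freely on the simplices, and distinct faces of a simplex lie in distinct orbits. Let $L$ be the second barycentric subdivision of $K$.

**Proposition 6.1.** *For every $r\ge1$ there are amenable subgroups $A_v\le G$, indexed by the vertices of $L$, such that $A_{gv}=gA_vg^{-1}$ and*
$$\Big|\bigcap_{v\in\sigma}A_v\Big|\ge r\quad\text{for every simplex }\sigma\text{ of }L .$$

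*Proof.* It suffices to find subgroups $\Lambda_\sigma\le N$, indexed by the simplices of $K$, such that:

- $\Lambda_{g\sigma}=g\Lambda_\sigma g^{-1}$ and $|\Lambda_\sigma|\ge r$;
- the groups along any chain of simplices generate an amenable group.

Indeed, a vertex $v$ of $L$ is a chain of simplices of $K$. Let $A_v$ be the group generated along that chain. A simplex of $L$ is a nested family of chains, so the corresponding intersection contains some $\Lambda_\sigma$.

Let $\sigma_1,\dots,\sigma_m$ represent the orbits of simplices of $K$, in order of nonincreasing dimension. Call a finite tuple in $N$ *large* if it generates a nonamenable group. Let $N$ act on tuples by simultaneous conjugation.

**Case 1: for every $k$, every $N$-invariant mean on $N^k$ gives mass zero to the large tuples.**

Take an atomless conjugation-invariant mean on $N$. Iterated integration gives a mean on arrays $(a_{i,s})\in N^{m\times r}$. This mean is invariant under conjugating any one coordinate by an element of $N$. Almost every array has distinct entries.

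Consider a chain with members $g_1\sigma_{i_1},\dots,g_k\sigma_{i_k}$. The indices $i_j$ are distinct. Conjugating the tuple
$$(g_j\,a_{i_j,s}\,g_j^{-1})_{j\le k,\ s\le r}$$
by $u\in N$ amounts to conjugating row $i_j$ by $g_j^{-1}ug_j\in N$, for each $j$. So the distribution of this tuple is an $N$-invariant mean, and the tuple is almost surely not large.

There are finitely many orbits of chains, so one array with distinct entries works for all of them. Put $\Lambda_{g\sigma_i}=g\langle a_{i,1},\dots,a_{i,r}\rangle g^{-1}$.

**Case 2: some invariant mean gives positive mass to the large tuples.**

Conditioning gives an $N$-invariant mean $\nu$ on the large tuples. We use Rosenblatt's standard lemma: a group acting on a set with an invariant mean and amenable stabilizers is amenable. It implies the following.

$(**)$ *If $H\le N$ is nonamenable, then the centralizer $C_H(z)$ is nonamenable for $\nu$-almost every tuple $z$.*

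Otherwise, condition $\nu$ on the $H$-invariant set where $C_H(z)$ is amenable, and apply the lemma.

We construct nonamenable groups $H_{i,s}\le N$, processing the pairs $(i,s)\in\{1,\dots,m\}\times\{1,\dots,r\}$ in lexicographic order. At step $(i,s)$, consider each earlier pair $(j,s')$ for which $g\sigma_i\subseteq\sigma_j$ for some $g$. This $g$ is unique, by regularity. By $(**)$, there is one large tuple $z$ whose centralizer in each of the finitely many groups $g^{-1}H_{j,s'}g$ is nonamenable. Replace each such $H_{j,s'}$ by its subgroup centralizing $gzg^{-1}$, and set $H_{i,s}=\langle z\rangle$. Shrinking a group preserves the commutation relations already obtained.

At the end, put $H_{g\sigma_i,s}=gH_{i,s}g^{-1}$. These groups are nonamenable. Moreover, $H_{\sigma,s}$ commutes with $H_{\sigma',s'}$ whenever $\sigma\subseteq\sigma'$ and $(\sigma,s)\ne(\sigma',s')$.

Choose equivariantly a noncentral element $a_{\sigma,s}$ of each $H_{\sigma,s}$. For $s\ne s'$, the element $a_{\sigma,s'}$ centralizes $H_{\sigma,s}$, so it differs from $a_{\sigma,s}$. Hence $\Lambda_\sigma=\langle a_{\sigma,1},\dots,a_{\sigma,r}\rangle$ has at least $r$ elements. The groups along a chain generate an abelian group. ∎

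## 7. Collapsing

Keep $K$ and $L$ as above, and let $\mathsf V$ be the vertex set of $L$. The barycentric ordering identifies the set $L_j$ of $j$-simplices with a subset of $\mathsf V^{j+1}$. Thus $C_*(L)$ is a subcomplex of
$$E_*=\mathbb Z[\mathsf V^{*+1}],$$
which, with the alternating face differential, is a free $\mathbb ZG$-resolution of $\mathbb Z$.

Let $G$ act on the right on a standard probability space $X$, possibly finite, preserving the measure. For a free $G$-set $\Xi$, the space $X\times_G\Xi$ consists of the classes $[xg,\xi]=[x,g\xi]$. It is a disjoint union of copies of $X$, one for each orbit in $\Xi$, and is measured accordingly.

**Lemma 7.1.** *For every $\eta>0$ there are a finite set $\Psi\subset G\setminus\{1\}$ and $\kappa>0$ with the following property. Suppose that the fixed set in $X$ of each element of $\Psi$ has measure less than $\kappa$. Then there are maps $\varphi_x:\mathsf V\to\mathsf V$, for $x\in X$, such that:*

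1. *$\varphi_x(gv)=g\varphi_{xg}(v)$, and $x\mapsto\varphi_x(v)$ is Borel with finite range for each $v$;*
2. *the images of the maps*
$$\varphi:X\times_GL_j\to X\times_G\mathsf V^{j+1},\qquad[x,\sigma]\mapsto[x,\varphi_x\sigma],$$
*have total measure less than $\eta$, summed over $j$.*

*Proof.* Fix representatives for the orbits of simplices of $L$, and let $m$ be their number. Apply Proposition 6.1 with $r>2m/\eta$. For each representative simplex $\sigma$, choose a set $F_\sigma\subset\bigcap_{w\in\sigma}A_w$ of size $r$.

For a representative vertex $v$, let $F_v\subset A_v$ be the union of the sets $g^{-1}F_\sigma g$, over the finitely many pairs $(\sigma,g)$ with $\sigma$ a representative and $gv\in\sigma$. Given $\varepsilon>0$, amenability provides a nonempty finite set $\Phi_v\subset A_v$ with
$$\sum_{a\in F_v}|a\Phi_v\triangle\Phi_v|<\varepsilon|\Phi_v| .$$
Choose $\Psi$ and $\kappa$ so that, for $x$ outside a set of measure at most $\varepsilon$, the map $a\mapsto xa$ is injective on every $F_\sigma$ and every $\Phi_v\cup F_v\Phi_v$.

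Fix $v$. Choose a finite Borel partition of $X$ such that, for $x$ outside a set of measure at most $2\varepsilon$, the points $xa$ with $a\in\Phi_v\cup F_v\Phi_v$ lie in distinct parts. Order the parts uniformly at random. Let $\theta_v(x)$ be the element $b\in\Phi_v$ for which $xb$ lies in the earliest part, breaking ties by a fixed rule.

For nonexceptional $x$ and $a\in F_v$, the element $a\theta_v(xa)$ is the corresponding minimizer over $a\Phi_v$. It differs from $\theta_v(x)$ with probability $|a\Phi_v\triangle\Phi_v|/|a\Phi_v\cup\Phi_v|$. So, for some ordering,
$$a\,\theta_v(xa)=\theta_v(x)\quad\text{for all }a\in F_v\tag{6}$$
outside a set of measure at most $3\varepsilon$.

For representative vertices $v$, define
$$\varphi_x(gv)=g\,\theta_v(xg)\,v .$$
This satisfies (1). Let $\sigma$ be a representative simplex, $gv\in\sigma$ and $a\in F_\sigma$. Put $a'=g^{-1}ag\in F_v$. If (6) holds at $xg$, then
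$$\varphi_x(agv)=ga'\theta_v(xga')v=g\theta_v(xg)v=\varphi_x(gv).$$
Hence, for $x$ outside a set of measure at most $(3\dim L+4)\varepsilon$, the $r$ cells $[xa,\sigma]=[x,a\sigma]$, $a\in F_\sigma$, are distinct and have the same image as $[x,\sigma]$.

The map $\varphi$ is piecewise a measure-preserving injection. So the measure of its image is the integral of the reciprocal of the fibre size. Summed over $j$, this is at most
$$m/r+m(3\dim L+4)\varepsilon,$$
which is less than $\eta$ for small $\varepsilon$. ∎

The map $\varphi$ commutes with taking faces. Its image cells therefore span a chain complex $D$. Every column of $d_j^D$ has $\ell^1$-norm at most $j+1$.

*Proof of Theorem C.* Take an essentially free p.m.p. action on $X$ satisfying MDC. For sofic $G$, one exists by (M1). Let $C$ be the induced complex of any finite model of $BG$. Let $K$ be the universal cover of a finite simplicial model of $BG$. It is regular.

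Apply Lemma 7.1. Since $\varphi_x(v)$ takes finitely many values for each $v$, the cells of $D$ involve only finitely many orbits of tuples. So $D$ is an augmented complex with tame differential, and $\sum_j\dim D_j<\eta$. By the Cauchy–Schwarz inequality,
$$\|d_j^D\|_{\log}\le\tau(|d_j^D|)\le(\dim D_j)^{1/2}\|d_j^D\|_2\le(j+1)\dim D_j .$$

Lemma 5.1 gives a chain map from $C$ to the induced complex of $L$. Composing with $\varphi$ gives $f:C\to D$. The same lemma gives $g:D\to C$ and a homotopy $gf\simeq1$, all through integer matrices.

The homology of $C$ over $\mathcal U$ is a retract of that of $D$, so it has dimension less than $\eta$. By Theorem 4.1 and Lemma 3.2,
$$0\le s_{\rm ev}(C),\ s_{\rm odd}(C)\le(\dim L+1)\eta .$$
Since $\eta$ is arbitrary, $C$ is exact and both quantities vanish. Proposition 3.3 gives $\rho^{(2)}(G)=0$. ∎

*Proof of Theorem D.* Let $P_*$ be a free $\mathbb ZG$-resolution of $\mathbb Z$, finitely generated through degree $n+1$. The infinite join $G*G*\cdots$ is contractible, so $P_*$ maps to the chain complex of its second barycentric subdivision, lifting the identity of $\mathbb Z$. Through degree $n+1$, the image lies in $C_*(L)$, where $L$ is the second subdivision of a regular subcomplex $K$.

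Choose also an augmentation-preserving chain map $E_*\to P_*$. The composite
$$P_*\to C_*(L)\xrightarrow{\ \iota\ }E_*\to P_*$$
is defined through degree $n+1$ and lifts the identity of $\mathbb Z$. Let $X=G_i\backslash G$, and let $\Bbbk$ be $\mathbb Z$ or $\mathbb F$. After applying $\Bbbk[X]\otimes_{\mathbb ZG}-$, the composite induces the identity on $H_n(G_i;\Bbbk)$.

Fix $\eta>0$. For large $i$, Lemma 7.1 applies to $X$ with the uniform measure. It gives a complex $D$ with fewer than $\eta[G:G_i]$ cells. As in [TD1], use the prism operator
$$\mathsf P[x,(v_0,\dots,v_j)]=\sum_{k=0}^j(-1)^k[x,(v_0,\dots,v_k,\varphi_xv_k,\dots,\varphi_xv_j)] .$$
It satisfies $d\mathsf P+\mathsf Pd=\varphi-\iota$. So $\iota$ factors through $D$ up to homotopy, and $H_n(G_i;\Bbbk)$ is a direct summand of $H_n(D;\Bbbk)$. In particular,
$$\dim_{\mathbb F}H_n(G_i;\mathbb F)<\eta[G:G_i].$$

The torsion subgroup of $H_n(D;\mathbb Z)$ embeds in that of $\operatorname{coker}d^D_{n+1}$. The order of the latter divides every nonzero minor of $d^D_{n+1}$ of size equal to its rank. Hadamard's inequality, used as in Gabber's torsion estimate, now gives
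$$\log|\operatorname{tors}H_n(G_i;\mathbb Z)|\le\eta[G:G_i]\log(n+2).$$
Let $i\to\infty$ and then $\eta\to0$. ∎
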